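# Solitary waves on a falling viscous film in two and three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct solitary waves for the free boundary Navier–Stokes equations on a no-slip incline, with gravity as the only external force. In three dimensions the waves decay in every direction along the wall, and they exist on vertical and nearly vertical walls. In particular, for any liquid with positive surface tension, every sufficiently thin film on a vertical wall carries such a wave. In two dimensions, solitary waves bifurcate from the flat film at the critical Reynolds number, for every inclination and all but finitely many values of the surface tension.

## 1. Introduction

### 1.1 The problem

A liquid with density $\varrho$, kinematic viscosity $\nu$ and surface tension $T$ flows down a plane of inclination $\theta\in(0,\pi/2]$. Scale lengths by the undisturbed thickness $h_0$ and velocities by $U_0=gh_0^2\sin\theta/(2\nu)$, and set
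$$R=\frac{U_0h_0}{\nu},\qquad G=2\cot\theta,\qquad \sigma=\frac{T}{\varrho\nu U_0}.$$

Let $x\in\mathbb R^d$, $d\in\{1,2\}$, be the coordinate along the wall, with $e_1$ pointing downhill. The fluid occupies $0<z<h(x)=1+\eta(x)$, so its dimension is $d+1$. After subtracting the hydrostatic pressure, a wave of speed $c$ solves
$$
\begin{aligned}
R(u-ce_1)\cdot\nabla u-\Delta u+\nabla p&=2e_1,\quad \operatorname{div}u=0 &&(0<z<h),\\
u&=0&&(z=0),\\
(pI-\mathbb Du)N&=(G\eta-\sigma H(\eta))N&&(z=h),
\end{aligned}\tag{1.1}
$$
and the kinematic condition
$$(u-ce_1)\cdot N=0\qquad(z=h).\tag{1.2}$$
Here $\mathbb Du=\nabla u+\nabla u^{T}$, $N=(-\nabla_x\eta,1)$, and $H(\eta)=\operatorname{div}_x\big(\nabla_x\eta/\sqrt{1+|\nabla_x\eta|^2}\big)$.

The flat film is $\eta=0$, $p=0$, $u=U(z)e_1$, where $U(z)=2z-z^2$. Its long-wave instability threshold is [4, 23]
$$R_c=\tfrac54\cot\theta=\tfrac58G.$$

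A *solitary wave* is a classical solution $(\eta,u,p)\in C^3\times C^2\times C^1$ with $\eta\not\equiv0$, such that $\eta$, $u-U(z)e_1$ and $p$ tend to zero uniformly as $|x|\to\infty$. For $d=2$ such a wave is called *fully localized*.

### 1.2 Previous results

Solitary waves on falling films were observed by Kapitza and Kapitza in 1949 [9]. Fully localized ones have also been observed [2].

The theory of these waves has been numerical or based on model equations. Planar pulses of long-wave models are studied in [18, 15]. Localized pulses were computed in [16, 21]. The Zakharov–Kuznetsov equation was formally derived for vertical films in [13]. Ueno and Iguchi [22] proved error estimates for planar long-wave models, but such estimates do not produce steady waves.

For the Navier–Stokes equations themselves, the strongest existence results I know are the following.

* **Forced solitary waves.** Leoni and Tice [12] constructed waves generated by an applied traveling force or stress. Koganemaru and Tice [10] extended this to inclines. These waves vanish when the forcing is removed.
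* **Unforced periodic waves, $d=1$.** Pukhnachev [17] treated the vertical wall. Nishida, Teramoto and Yoshihara [14] proved a Hopf bifurcation theorem under spectral hypotheses. Abraham and Wheeler [1] recently constructed global branches.
* **Unforced fronts, $d=1$.** Stevenson and Tice [20] constructed bores joining two different heights, in a shallow regime with Navier slip.

To my knowledge, no solitary wave of (1.1)–(1.2) has been constructed before, in either dimension.

### 1.3 Results

We use one nonelementary result [11; 7, Lemma 2.1]. For $d\in\{1,2\}$, the equation $-\Delta Q+Q=Q^2$ has a unique positive radial solution in $H^1(\mathbb R^d)$. It is a Schwartz function, and
$$\ker_{H^2}(1-\Delta-2Q)=\operatorname{span}\{\partial_1Q,\dots,\partial_dQ\}.\tag{1.3}$$
Put $\Gamma_d=\|\Delta Q\|_{L^2}^2/\|\nabla Q\|_{L^2}^2$. For $d=1$ we have $Q(X)=\frac32\operatorname{sech}^2(X/2)$ and
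$$\int Q'^2=\tfrac65,\qquad\int Q''^2=\tfrac67,\qquad\int QQ'^2=\tfrac{36}{35}.\tag{1.4}$$

All our waves have the form
$$c=2+2\varepsilon^2,\qquad \eta(x)=\varepsilon^2\big(Q(\varepsilon x)+o(1)\big)\quad\text{uniformly in }x.\tag{1.5}$$

**Theorem A.** *Let $d\in\{1,2\}$, $\sigma_0>0$ and $\alpha\in(0,1)$. There is $\mu>0$ such that (1.1)–(1.2) has a solitary wave whenever*
$$\sigma\ge\sigma_0,\qquad 0<R\sigma\le\mu,\qquad dR_c\le\alpha R.$$
*It is even in $x_2$ if $d=2$. As $R\sigma\to0$ it satisfies (1.5), with*
$$\varepsilon^2=(1+o(1))\,\frac{8(R-dR_c)}{5d\,\Gamma_d\,\sigma}.$$

On a vertical wall, $R_c=0$, $\sigma=2T/(\varrho gh_0^2)$ and $R\sigma=Th_0/(\varrho\nu^2)$. This gives the following.

**Corollary.** *Fix $\varrho,\nu,T,g>0$. Every sufficiently thin film on a vertical wall carries a fully localized three-dimensional solitary wave, and also a two-dimensional one.*

**Theorem B.** *Let $d=1$ and $\theta\in(0,\pi/2)$. There are a number $\sigma_\theta\in\mathbb R$ and a finite set $\Sigma_\theta\subset[0,\infty)$, empty for $\theta$ close to $\pi/2$, with the following property. For each $\sigma\in[0,\infty)\setminus\Sigma_\theta$ and all small $\varepsilon>0$ there is a solitary wave satisfying (1.5), at a Reynolds number*
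$$R(\varepsilon)=R_c+\tfrac{25}{56}(\sigma-\sigma_\theta)\varepsilon^2+o(\varepsilon^2).$$
*The function $R(\varepsilon)$ is continuous. In particular, if $\sigma>\sigma_\theta$, every $R$ slightly above $R_c$ is attained.*

The waves have small amplitude, and no claim is made about their stability.

### 1.4 Method

The central idea comes from Leoni and Tice [12]. They solve the Stokes problem with prescribed surface stress and combine the conditions on $\eta$ into one equation $\rho(D)\eta=\psi$. Their symbol degenerates anisotropically: $|\rho(k)|\asymp|k_1|+|k|^2$ near $0$. Mass conservation supplies a factor $|k|$ in $\hat\psi$, and $|k|/\rho$ is locally square integrable. Hence $\eta$ is a decaying function.

We apply this reduction around the shear flow, at speeds close to $2$, where the term linear in $k_1$ almost cancels. The formal limit is the steady Zakharov–Kuznetsov equation $\partial_1(\Delta w-w+w^2)=0$. For $d=2$ the errors are not $x_1$-derivatives, so $\partial_1$ cannot be cancelled. The weak damping in $\operatorname{Re}\rho$ must control the frequencies near $k_1=0$.

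On a vertical wall this damping is only of order $|k|^4$, and $|k|/\rho$ is no longer locally square integrable. We therefore use Fourier–Lebesgue spaces with the conjugate exponents $3/2$ and $3$, and extract the first-order lubrication terms exactly.

The lubrication ansatz is Benney's [6]. A nonlinear reduction through the stress problem also appears in [3], for forced periodic waves. Perturbing a nondegenerate long-wave profile is a standard method for conservative problems [5, 8, 19]. The energy balance in Section 6 is familiar from the model equations [21].

**Notation.** We write vectors as $u=(u_\parallel,u_\perp)\in\mathbb C^d\times\mathbb C$, and set $\kappa=|k|$, $\langle k\rangle=(1+\kappa^2)^{1/2}$ and $D=-i\nabla_x$.

## 2. The linear stress problem

Throughout, either $R_0=0$, or $d=1$ and $R_0>0$. For $k\in\mathbb R^d$ consider, on $0<y<1$,
$$
\begin{gathered}
R\big[ik_1(U-c)v+U'v_\perp e_1\big]-(\partial_y^2-\kappa^2)v+(ik,\partial_y)q=f,\\
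ik\cdot v_\parallel+\partial_yv_\perp=g,\\
v(0)=0,\qquad(-\partial_yv_\parallel-ikv_\perp,\;q-2\partial_yv_\perp)(1)=t.
\end{gathered}\tag{2.1}
$$
For functions of $y$, $|\cdot|$ denotes the supremum norm, except under an integral in $y$.

**Lemma 1.** *There is a neighborhood $\mathcal O\subset\mathbb C^2$ of $(2,R_0)$ such that, for $(c,R)\in\mathcal O$, problem (2.1) has a unique solution $(v,q)\in C^2\times C^1$ for all $(f,g,t)\in C^0\times C^1\times\mathbb C^{d+1}$. The solution operator is analytic in $(k,c,R)$. Uniformly in these parameters,*
$$\langle k\rangle^2|v|+\langle k\rangle|\partial_yv|+|\partial_y^2v|+\langle k\rangle|q|+|\partial_yq|\lesssim|f|+\langle k\rangle|g|+|\partial_yg|+\langle k\rangle|t|.\tag{2.2}$$

*Proof.* By a Neumann series it suffices to treat $(c,R)=(2,R_0)$. Use the divergence equation to eliminate $\partial_yv_\perp$ and $\partial_y^2v_\perp$. Then $Y=(\langle k\rangle^2v,\langle k\rangle\partial_yv_\parallel,\langle k\rangle q)$ solves a system
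$$\partial_yY=\langle k\rangle\big(A(k,y)Y+F\big)$$
of size $2d+2$, with $2d+2$ boundary conditions. The matrix $A$ is bounded, and $|F|$ is controlled by the right side of (2.2). In particular, uniqueness implies existence.

If $f=g=0$, testing with $\bar v$ gives
$$t\cdot\bar v(1)+\tfrac12\int_0^1|\mathbb Dv|^2+R_0\int_0^1\big(ik_1(U-2)|v|^2+U'v_\perp\bar v_1\big)=0,\tag{2.3}$$
where $\nabla_x$ is replaced by $ik$. Suppose $t\cdot\bar v(1)=0$. We claim that $v=0$.

If $R_0=0$, or if $k=0$ (which forces $v_\perp=0$), then $\mathbb Dv=0$. Since $v(0)=0$, this gives first $v_\perp=0$ and then $v_\parallel=0$. Otherwise $d=1$, and $v=(\phi',-ik\phi)$ with $\phi(0)=0$. Since $U'(1)=0$ and $U''=-2$, the imaginary part of (2.3) reads
$$-R_0k\int_0^1\big((2-U)|v|^2+|\phi|^2\big)=0.$$
As $U\le1$, the claim follows. For zero data we then also have $q'=0$ and $q(1)=0$. This proves uniqueness.

The operator in (2.1) is polynomial in $(k,c,R)$. Its inverse is therefore analytic, and (2.2) holds for bounded $k$.

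Suppose (2.2) fails. Then there are $|k_j|\to\infty$ and solutions with $\sup|Y_j|=|Y_j(y_j)|=1$ for which the right side of (2.2) tends to zero. Rescale by $y=y_j+s/\langle k_j\rangle$. By Arzelà–Ascoli, a subsequence converges locally uniformly to a bounded nonzero solution of the homogeneous system with $R=0$ and $|k|=1$. It is defined either on the line, or on a half-line with the homogeneous Dirichlet or stress condition at the endpoint.

The characteristic roots of this system are $\pm1$, so the limit decays exponentially. Testing with $\bar v$ gives $\mathbb Dv=0$. Hence $v=0$ and $q=0$, a contradiction. ∎

## 3. The surface symbol

Linearize (1.1) at the flat film with $\eta=e^{ik\cdot x}$. Because $U'(1)=0$ and $U''=-2$, the result is (2.1) with
$$f=g=0,\qquad t=(-2e_1,\;G+\sigma\kappa^2).$$
The linearization of $-(u-ce_1)\cdot N$ thus has the symbol
$$\rho(k;c,R)=ik_1(1-c)-v_\perp(1).\tag{3.1}$$
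For real parameters, $\rho(-k)=\overline{\rho(k)}$. If $d=2$, then $\rho$ is even in $k_2$.

### 3.1 Long waves

Following Squire's transformation, put $\varphi=-v_\perp$, $\Pi=\kappa^2q$ and $\beta=ik_1R$. Then $\varphi'=ik\cdot v_\parallel$, and
$$
\begin{gathered}
\varphi'''=\kappa^2\varphi'-\Pi+\beta\big[(U-c)\varphi'-U'\varphi\big],\\
\Pi'=-\kappa^2(\varphi''-\kappa^2\varphi)+\kappa^2\beta(U-c)\varphi,\\
\varphi(0)=\varphi'(0)=0,\qquad(\varphi''+\kappa^2\varphi)(1)=\tau_1,\qquad(\Pi+2\kappa^2\varphi')(1)=\tau_2,
\end{gathered}\tag{3.2}
$$
with $\tau_1=2ik_1$ and $\tau_2=\kappa^2(G+\sigma\kappa^2)$.

For arbitrary $\tau_1,\tau_2$, this system is uniquely solvable at $\kappa=\beta=0$. So $\varphi(1)=a\tau_1+b\tau_2$, where $a,b$ are analytic in $(\kappa^2,\beta,c)$ near $(0,0,2)$ and have real Taylor coefficients. After shrinking $\mathcal O$, there is $\kappa_0>0$ such that
$$\rho=ik_1(1-c+2a)+\kappa^2(G+\sigma\kappa^2)\,b\qquad(\kappa\le\kappa_0).\tag{3.3}$$

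If $\beta=0$ and $\kappa>0$, then $\varphi=Ay\sinh\kappa y+B(\kappa y\cosh\kappa y-\sinh\kappa y)$. With $C=\cosh\kappa$ and $S=\sinh\kappa$, the conditions at $y=1$ become
$$2\kappa\big[(C+\kappa S)A+\kappa^2CB\big]=\tau_1,\qquad2\kappa^3\big[CA+(\kappa S-C)B\big]=\tau_2.$$
Solving them gives
$$a|_{\beta=0}=\frac1{2(C^2+\kappa^2)},\qquad b|_{\beta=0}=\frac{CS-\kappa}{2\kappa^3(C^2+\kappa^2)}\asymp\langle k\rangle^{-3}.\tag{3.4}$$
Thus (3.3) holds for all $k$ when $R=0$. At $\beta=0$ we have $2a=1-2\kappa^2+O(\kappa^4)$ and $b=\frac13+O(\kappa^2)$.

To expand in $\beta$ at $\kappa=0$, we use the identity
$$\varphi(1)=-\tfrac12\int_0^1U\varphi'''\qquad\text{if }\varphi(0)=\varphi'(0)=\varphi''(1)=0.\tag{3.5}$$
For $(\tau_1,\tau_2)=(1,0)$ the leading term is $y^2/2$, and the coefficient of $\beta$ has third derivative $y^2-cy$. Hence
$$\partial_\beta a(0,0,c)=\tfrac{5c}{24}-\tfrac3{20},\qquad\partial_\beta a(0,0,2)=\tfrac4{15}.\tag{3.6}$$

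**Lemma 2.** *Let $d=1$, $\theta<\pi/2$ and $R_0=R_c$.*

*(i) There is a real number $\gamma=\gamma(\theta)$ such that, for fixed $\sigma$ and small $k,\varepsilon$,*
$$\rho(k;2+2\varepsilon^2,R_0)=-2ik(\varepsilon^2+k^2)-\tfrac56R_0\varepsilon^2k^2+\big(\tfrac\sigma3+\gamma\big)k^4+O\big(|k|(\varepsilon^2+k^2)^2\big).$$
*The real part of the error is $O(k^2(\varepsilon^2+k^2)^2)$.*

*(ii) The set $\Sigma_\theta$ of $\sigma\ge0$ for which $\rho(\cdot\,;2,R_0)$ has a nonzero real root is finite. It is empty for $\theta$ close to $\pi/2$.*

*Proof.* (i) Since $k^2G=-\frac85ik\beta$, formula (3.3) becomes
$$\rho=ikW+\sigma k^4b,\qquad W=1-c+2a-\tfrac85\beta b.$$
At $\kappa=0$ and $c=2$ we have $W=\psi(1)-1$, where
$$\psi'''=\tfrac85\beta+\beta\big[(U-2)\psi'-U'\psi\big],\qquad\psi(0)=\psi'(0)=0,\quad\psi''(1)=2.$$
Expand $\psi=y^2+\beta\psi_1+\beta^2\psi_2+\cdots$. Then $\psi_1'''=2y^2-4y+\frac85$, so $\psi_1=-U^2U'/60$ and $\psi_1(1)=0$. By (3.5), integration by parts and the substitution $s=1-y$,
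$$\psi_2(1)=\tfrac12\int_0^1(3U-2)U'\psi_1\,dy=-\tfrac1{30}\int_0^1s^2(1-s^2)^2(1-3s^2)\,ds=0.$$

Now substitute $\kappa^2=k^2$ and $\beta=ikR_0$. Then $W$ is a power series in $ik$ and $c-2$ with real coefficients. By the last computation, (3.4) and (3.6),
$$W=-(c-2)-2k^2+\tfrac5{12}(c-2)R_0\,ik+\gamma(ik)^3+O\big((|c-2|+k^2)^2\big)$$
for some real $\gamma$. This gives the expansion. The last assertion of (i) holds because $\operatorname{Re}\rho$ is even in $k$.

(ii) Write $\rho=\rho^\flat+\sigma k^2m$, where $\rho^\flat=\rho|_{\sigma=0}$ and $m(k)=-v_\perp(1)$ for the data $f=g=0$, $t=(0,1)$.

At $(c,R)=(2,R_0)$ we have $m(k)\ne0$ for $k\ne0$. Otherwise the claim following (2.3) would give $v=0$, and then $q=0$, contradicting $t\neq0$.

When $f=g=0$, estimate (2.2) shows that the term multiplied by $R$ in (2.1) is $O(|t|)$. Applying (2.2) again, $v$ differs from its value at $R=0$ by $O(\langle k\rangle^{-2}|t|)$. Together with (3.4), this gives, uniformly on $\mathcal O$,
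$$m=\frac1{2|k|}+O(k^{-2}),\qquad\rho^\flat=ik(1-c)+O(|k|^{-1})\qquad(|k|\to\infty).\tag{3.7}$$

At $(c,R)=(2,R_0)$, the function $Z=-\rho^\flat/(k^2m)$ is real-analytic on $(0,\infty)$, and $\Sigma_\theta=Z((0,\infty))\cap[0,\infty)$. By (i) and (3.7),
$$Z(k)=6i/k+O(1)\quad(k\to0),\qquad Z(k)\to2i\quad(k\to\infty).$$
So $\operatorname{Im}Z$ has finitely many zeros, and $\Sigma_\theta$ is finite.

Both asymptotic formulas are uniform for small $R_0$. At $R_0=G=0$, (3.4) gives $\operatorname{Im}Z=(1-2a)/(k^3b)>0$ for all $k>0$. By continuity, $\operatorname{Im}Z>0$ on $(0,\infty)$ for all small $R_0$. ∎

### 3.2 The two regimes

From now on,
$$c=2+2\varepsilon^2,\qquad R=R_0+\varepsilon\lambda,\quad|\lambda|<2,\qquad\delta=(1+\sigma)\varepsilon,$$
and $\rho_0(k)=\rho(k;c,R_0)$. We treat two regimes together.

* **(V), nearly vertical:** $d\in\{1,2\}$, $R_0=0$, $\sigma\ge\sigma_0$ and $0\le G\le G_0\sigma\varepsilon^2$.
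* **(I), inclined:** $d=1$, $R_0=R_c$, with $\theta<\pi/2$ and $\sigma\in[0,\infty)\setminus\Sigma_\theta$ fixed.

We always assume that $\delta$ is small. Constants depend only on $(\sigma_0,G_0)$ in (V), and on $(\theta,\sigma)$ in (I). Limits are taken along arbitrary sequences of admissible parameters with $\delta\to0$. Note that $\varepsilon\le\delta$, and that $\sigma$ may be unbounded in (V).

**Lemma 3.** *In both regimes,*
$$|\rho_0(k)|\gtrsim|k_1|\frac{\varepsilon^2+\kappa^2}{\langle k\rangle^2}+(1+\sigma)\frac{\kappa^4}{\langle k\rangle^3},\tag{3.8}$$
$$|\partial_R\rho|\lesssim\frac{|k_1|\kappa}{\langle k\rangle^2}+(1+\sigma)\frac{\kappa^4}{\langle k\rangle^3}\lesssim\varepsilon^{-1}|\rho_0|,\qquad|\partial_c\rho|\lesssim\varepsilon^{-2}|\rho_0|.\tag{3.9}$$
*For each $\xi\in\mathbb R^d$, uniformly in $\lambda$,*
$$\varepsilon^{-3}\rho_0(\varepsilon\xi)\to-2i\xi_1(1+|\xi|^2),\qquad\varepsilon^{-2}\partial_R\rho(\varepsilon\xi)\to-\tfrac8{15}\xi_1^2.\tag{3.10}$$

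*Proof.* In (V), with $a,b$ given by (3.4),
$$\rho_0=-ik_1(2\varepsilon^2+1-2a)+\kappa^2(G+\sigma\kappa^2)b.\tag{3.11}$$
Since $1-2a\ge\kappa^2/\langle k\rangle^2$, this proves (3.8). It also proves the first limit in (3.10), because $G/\varepsilon$ and $\sigma\varepsilon$ are $O(\delta)$.

In (I), Lemma 2(i) gives the first limit, and it gives (3.8) for small $k$. For large $k$, (3.7) gives $\operatorname{Im}\rho_0=(1-c)k+O(1)$. On the remaining compact set, use $\sigma\notin\Sigma_\theta$ and continuity in $c$.

For $\kappa\le\kappa_0$, differentiating (3.3) gives
$$\partial_R\rho=-2k_1^2\,\partial_\beta a+ik_1\kappa^2(G+\sigma\kappa^2)\,\partial_\beta b.$$
With (3.6), this yields the second limit and the bound on $\partial_R\rho$ in this range. Also $\partial_cb=O(|\beta|)$ by (3.4), so $|\partial_c\rho|\lesssim|k_1|+\sigma\kappa^4\lesssim\varepsilon^{-2}|\rho_0|$.

For $\kappa\ge\kappa_0$, Lemma 1 gives $|v_\perp(1)|\lesssim(1+\sigma)\kappa$ in (3.1), uniformly on $\mathcal O$. Cauchy's estimates in $(c,R)$ complete the proof of (3.9). ∎

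## 4. Reduction to an equation for the surface

### 4.1 Function spaces

Put $X=\varepsilon x$ and write $f=\int\hat f(\xi)e^{i\xi\cdot X}d\xi$. A multiplier $m(D)$ then has symbol $m(\varepsilon\xi)$. Let $A_\ell$ be the space with norm
$$[f]_\ell=\max\big(\|\hat f\|_{L^1},\|\hat f\|_{L^\ell}\big),\qquad1\le\ell\le\infty.$$
For functions of $(X,y)$, we regard $\hat f$ as taking values in $C[0,1]$. These norms increase with $\ell$. Elements of $A_\ell$ are continuous and tend to zero as $|X|\to\infty$, uniformly in $y$. Young's inequality gives
$$
\begin{aligned}
[fg]_\ell&\le[f]_1[g]_\ell,&[fg]_3&\le[f]_{3/2}[g]_{3/2},\\
[fg]_\infty&\le[f]_{3/2}[g]_3,&[fg]_\infty&\le[f]_2[g]_2.
\end{aligned}\tag{4.1}
$$

For $0\le\delta\le1$, let $\mathcal X_\delta$ be the Banach space with norm
$$\|w\|=[w]_{3/2}+[\nabla_X^2w]_3+\delta[\nabla_X^3w]_3,$$
the last term being absent if $\delta=0$. Hölder's inequality gives $[\nabla_Xw]_2\lesssim\|w\|$. By Leibniz's rule and (4.1),
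$$[w\tilde w]_3+[\nabla_X^2(w\tilde w)]_\infty+\delta[\nabla_X^3(w\tilde w)]_\infty\lesssim\|w\|\,\|\tilde w\|.\tag{4.2}$$
In particular, $\mathcal X_\delta$ is an algebra, uniformly in $\delta$.

The next lemma replaces the anisotropic integrability estimate of [12, Section 5].

**Lemma 4.** *Multiplication of $\hat f$ by $\Theta(\xi)=|\xi|/(|\xi_1|+|\xi|^4)$ is bounded from $A_\infty$ to $\mathcal X_1$.*

*Proof.* On $|\xi|\ge1$ we have $|\xi|^3\Theta\le1$. On the unit ball it suffices to show that $\Theta\in L^{3/2}$ and $|\xi|^2\Theta\in L^3$. This is clear for $d=1$. For $d=2$,
$$\Theta\lesssim1+\frac{|\xi_2|}{|\xi_1|+\xi_2^4},\qquad|\xi|^2\Theta\lesssim1+\frac{|\xi_2|^3}{|\xi_1|+\xi_2^4}.$$
For $\ell>1$ we have $\int(|\xi_1|+\xi_2^4)^{-\ell}d\xi_1=C_\ell|\xi_2|^{4-4\ell}$. The two claims thus reduce to the local integrability of $|\xi_2|^{-1/2}$ and $|\xi_2|$. ∎

Let $\eta=\varepsilon^2w$ with $\|w\|<M_0:=\|Q\|_{\mathcal X_1}+2$. Since $\nabla_x=\varepsilon\nabla_X$,
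$$[\eta]_{3/2}\lesssim\varepsilon^2,\qquad[\nabla_x\eta]_2\lesssim\varepsilon^3,\qquad[\nabla_x^2\eta]_3+(1+\sigma)[\nabla_x^3\eta]_3\lesssim\varepsilon^4.\tag{4.3}$$

Consider a monomial $P$ in $\eta$ and its first three $x$-derivatives. Its *order* is the total number of derivatives it contains. If the order is at least two, then
$$[P]_3\lesssim\varepsilon^4,\qquad\text{and}\qquad[P]_\infty\lesssim\varepsilon^6\ \text{ if $P$ is nonlinear.}\tag{4.4}$$
Indeed, a nonlinear $P$ contains either two first derivatives, or a second or third derivative together with another factor. In both cases (4.1) and (4.3) apply.

### 4.2 The nonlinear stress problem

Let $B_1(\eta)$ and $B_2(\eta)$ be the polynomials obtained from
$$\tfrac c{12}(1+\eta)^5-\tfrac3{70}(1+\eta)^7\qquad\text{and}\qquad\tfrac1{12}(1+\eta)^4$$
by deleting the constant and linear terms. Let $\chi$ be the indicator function of $\{\kappa\le1\}$, and put $\omega(k)=\kappa\langle k\rangle^{-3}$. In this subsection $\partial_1=\partial_{x_1}$. For complex $\eta$, the equations are understood in the flattened variable $y=z/h$.

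**Proposition 5.** *Let $\delta$ be small, $\|w\|<M_0$, $\eta=\varepsilon^2w$, and let $(c,R)\in\mathcal O$ be arbitrary. Then (1.1) has a solution $(u,p)$ for which $\mathcal K:=-(u-ce_1)\cdot N|_{z=h}$ satisfies*
$$\mathcal K=\rho(D)\eta+2\partial_1(\eta^2)+\chi(D)\big[R\partial_1^2B_1(\eta)-G\Delta_xB_2(\eta)\big]+\omega(D)r.\tag{4.5}$$
*Here $r\in A_\infty$ is analytic in $(w,c,R)$, and $[r]_\infty\lesssim\varepsilon^6$.*

*For real $(w,c,R)$ the solution is real and classical, and it tends to the flat film as $|x|\to\infty$. If $w$ is even in $X_2$, so is $\mathcal K$.*

*Proof.* **Step 1: approximate solution.** Define
$$
\begin{aligned}
\bar u_\parallel&=(2hz-z^2)e_1+G\big(\tfrac12z^2-hz\big)\nabla_x\eta+R\Big(\tfrac16hz^4-\tfrac13cz^3+\big(ch^2-\tfrac23h^4\big)z\Big)\partial_1\eta\,e_1,\\
\bar u_\perp&=-z^2\partial_1\eta,\\
\bar p&=G\eta-\sigma H(\eta)-2(z+h)\partial_1\eta.
\end{aligned}
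$$
At $z=0$ we have $\bar u=0$. At $z=h$ we have $\partial_z\bar u_\parallel=0$ and $\bar p-2\partial_z\bar u_\perp=G\eta-\sigma H(\eta)$. Moreover,
$$\partial_z\bar p=\partial_z^2\bar u_\perp,\qquad\partial_z^2\bar u_\parallel=-2e_1+G\nabla_x\eta+R(2hz^2-2cz)\partial_1\eta\,e_1.$$
Up to terms of order at least two,
$$\operatorname{div}\bar u=0,\qquad(\bar u-ce_1)\cdot\nabla\bar u=(2hz^2-2cz)\partial_1\eta\,e_1.$$

Insert $(\bar u,\bar p)$ into (1.1) and set $z=hy$. The momentum residual is $-\sigma(\nabla_xH(\eta),0)$ plus a sum of monomials of order at least two, involving at most third derivatives of $\eta$. The divergence and stress residuals are sums of monomials of order at least two, involving at most second derivatives. All these monomials have bounded coefficients that are polynomial in $y$.

For corrections $V=(v,q)$ with $v|_{y=0}=0$, and for data $(f,g,t)$, use the norms
$$
\begin{aligned}
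\|V\|_{E_\ell}&=\sum_{j\le2}[\nabla_{x,y}^jv]_\ell+\sum_{j\le1}[\nabla_{x,y}^jq]_\ell,\\
\|(f,g,t)\|_{Y_\ell}&=[f]_\ell+\sum_{j\le1}\big([\nabla_{x,y}^jg]_\ell+[\nabla_x^jt]_\ell\big).
\end{aligned}
$$
Let $-\mathcal S(\eta)$ be the triple of residuals, and let $\mathcal S_1\eta$ be the linear part of $\mathcal S$. Then
$$\|\mathcal S_1\eta\|_{Y_3}\lesssim\varepsilon^4,\qquad\|\mathcal S(\eta)-\mathcal S_1\eta\|_{Y_\infty}\lesssim\varepsilon^6.\tag{4.6}$$
For the monomials this is (4.4). For the curvature, write schematically
$$\nabla_xH(\eta)=\nabla_x\Delta_x\eta+a_1(\nabla_x\eta)\nabla_x^3\eta+a_2(\nabla_x\eta)(\nabla_x^2\eta)^2,$$
where $a_1,a_2$ are convergent power series and $a_1(0)=0$. By (4.3), $\sigma$ times the first term is $O(\varepsilon^4)$ in $A_3$. Likewise, $\sigma$ times the other two terms is $O(\varepsilon^7+\sigma\varepsilon^8)=O(\varepsilon^7)$ in $A_\infty$.

**Step 2: correction.** Put $(u,p)=(\bar u,\bar p)+V$. Flattening replaces $\nabla_x$ by $\nabla_x-yh^{-1}\nabla_x\eta\,\partial_y$, and $\partial_z$ by $h^{-1}\partial_y$. So (1.1) becomes
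$$\mathcal LV=\mathcal S(\eta)+\mathcal P(\eta)V+\mathcal Q(\eta)(V,V).\tag{4.7}$$
Here $\mathcal L$ is the operator whose Fourier transform is (2.1), and $\mathcal Q$ comes from $-Rv\cdot\nabla v$.

The operator $\mathcal P(\eta)$ involves no higher derivatives of $V$ than $\mathcal L$ does. Its coefficients are polynomials in $y,h^{-1},\eta,\nabla_x\eta,\nabla_x^2\eta$ that vanish when $\eta\equiv0$, and they do not involve $\sigma$. Second derivatives of $\eta$ occur only in its momentum component. Expanding $h^{-1}$ in a geometric series and using (4.1) and (4.3), we get
$$\|\mathcal P(\eta)V\|_{Y_\infty}\lesssim\varepsilon^2\|V\|_{E_3},\qquad\|\mathcal Q(\eta)(V,V')\|_{Y_\infty}\lesssim\|V\|_{E_3}\|V'\|_{E_3}.$$

By Lemma 1, $\mathcal L^{-1}:Y_\ell\to E_\ell$ is bounded for $\ell=3,\infty$, uniformly in $\varepsilon$. The contraction principle gives a unique solution of (4.7) in a small fixed ball of $E_3$, analytic in $(w,c,R)$. Put $\tilde V=(\tilde v,\tilde q)=V-\mathcal L^{-1}\mathcal S_1\eta$. By (4.6) and (4.7),
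$$\|V\|_{E_3}\lesssim\varepsilon^4,\qquad\|\tilde V\|_{E_\infty}\lesssim\varepsilon^6,\tag{4.8}$$
and $\tilde V$ is analytic with values in $E_\infty$.

Reality and reflection symmetry follow from uniqueness. Regularity and decay follow because $\eta$, $v$ and $q$ have respectively three, two and one derivatives in $A_1$.

The linearized velocities in the variables $y$ and $z$ differ by $y\eta U'(y)e_1$, which does not affect $u_\perp$. So the part of $\mathcal K$ that is linear in $\eta$ is $\rho(D)\eta$, by (3.1).

**Step 3: frequencies $\kappa\le1$.** Incompressibility gives
$$\mathcal K=-c\partial_1\eta+\operatorname{div}_x\int_0^hu_\parallel\,dz.$$
Direct integration gives
$$\int_0^hu_\parallel\,dz=\tfrac23h^3e_1+R\,\partial_1\big(\tfrac c{12}h^5-\tfrac3{70}h^7\big)e_1-\tfrac G{12}\nabla_x(h^4)+h\int_0^1v_\parallel\,dy.$$
Hence
$$\mathcal K=\rho(D)\eta+2\partial_1(\eta^2)+R\partial_1^2B_1-G\Delta_xB_2+\operatorname{div}_x\Phi,$$
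where
$$\Phi=\tfrac23\eta^3e_1+\int_0^1(\eta v_\parallel+\tilde v_\parallel)\,dy.$$
By (4.1), (4.3) and (4.8), $[\Phi]_\infty\lesssim\varepsilon^6$. For $\kappa\le1$ set $\hat r=i\langle k\rangle^3\kappa^{-1}k\cdot\hat\Phi$.

**Step 4: frequencies $\kappa>1$.** Here we use the trace formula $\mathcal K=(u_\parallel-ce_1)\cdot\nabla_x\eta-u_\perp$. It shows that
$$\Psi:=\mathcal K-\rho(D)\eta-2\partial_1(\eta^2)$$
is the sum of $(v_\parallel\cdot\nabla_x\eta-\tilde v_\perp)|_{y=1}$ and of nonlinear monomials in $\eta$ and $\nabla_x\eta$. By (4.3), (4.4) and (4.8), $[\Delta_x\Psi]_\infty\lesssim\varepsilon^6$. For $\kappa>1$ set $\hat r=\langle k\rangle^3\kappa^{-1}\hat\Psi$. This proves (4.5) and the stated properties of $r$. ∎

## 5. Solving the surface equation

In this section and the next, derivatives of $w$ and $Q$ are taken in $X$. Let $\mathcal X_\delta^e$ be the subspace of real functions in $\mathcal X_\delta$, even in $X_2$ if $d=2$.

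**Proposition 6.** *In either regime, for small $\delta$, there is $(w,\lambda)\in\mathcal X_\delta^e\times\mathbb R$ with*
$$\mathcal K=0,\qquad\|w-Q\|+|\lambda|=o(1).$$
*For fixed $\theta$ and $\sigma$, it depends continuously on $\varepsilon$.*

*Proof.* **Step 1: division by the symbol.** By (3.8), $\rho_0$ vanishes only at $k=0$. So $\mathcal K=0$ is equivalent to the vanishing of
$$F_\varepsilon(w,\lambda):=\varepsilon^{-2}\rho_0(D)^{-1}\mathcal K=w-J_\varepsilon(w^2)+\int_0^\lambda N_\varepsilon(\lambda')w\,d\lambda'+\mathcal E(w,\lambda).$$
Here $J_\varepsilon$ and $N_\varepsilon(\lambda)$ are the multipliers with symbols
$$j_\varepsilon(\xi)=\frac{-2i\varepsilon^3\xi_1}{\rho_0(\varepsilon\xi)},\qquad n_\varepsilon(\xi,\lambda)=\frac{\varepsilon\,\partial_R\rho(\varepsilon\xi;c,R_0+\varepsilon\lambda)}{\rho_0(\varepsilon\xi)},$$
and $\mathcal E$ comes from the last two terms of (4.5).

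We claim that
$$\|\mathcal E(w,\lambda)\|\lesssim\varepsilon\qquad(\|w\|<M_0,\ |\lambda|<2).\tag{5.1}$$

First, $\chi k_1^2/\rho_0=O(\varepsilon^{-1})$ by (3.8). The same bound holds for $\chi G\kappa^2/\rho_0$: use (3.11) in (V), and $\kappa=|k_1|$ in (I). Since $\|B_j(\eta)\|\lesssim\varepsilon^4$, the terms containing $B_1,B_2$ contribute $O(\varepsilon)$.

Second, (3.8) and $\varepsilon\le\delta\le1$ give
$$\frac{\varepsilon^{-2}\omega(\varepsilon\xi)}{|\rho_0(\varepsilon\xi)|}\lesssim\frac{\varepsilon^{-4}|\xi|}{|\xi_1|+\delta|\xi|^4}\le\varepsilon^{-5}\Theta(\xi).$$
Lemma 4 and $[r]_\infty\lesssim\varepsilon^6$ now prove (5.1). Since $\mathcal E$ is analytic, Cauchy's estimates show that its derivative is $O(\varepsilon)$ on the unit ball about $(Q,0)$.

**Step 2: limits of the multipliers.** Let $J=(1-\Delta_X)^{-1}$. Lemma 3 gives
$$|j_\varepsilon|\lesssim\langle\xi\rangle^{-2}+\varepsilon^2,\qquad|n_\varepsilon|\lesssim1,$$
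and, whenever $\xi_1\ne0$,
$$j_\varepsilon\to\langle\xi\rangle^{-2},\qquad n_\varepsilon\to-\tfrac4{15}i\xi_1\langle\xi\rangle^{-2}.$$
Dominated convergence yields, uniformly in $\lambda$,
$$\big\|N_\varepsilon(\lambda)Q+\tfrac4{15}J\partial_1Q\big\|=o(1).\tag{5.2}$$

For $d=2$ the convergence of $j_\varepsilon$ is not uniform. Nevertheless,
$$\|(J_\varepsilon-J)(w\tilde w)\|\le o(1)\,\|w\|\,\|\tilde w\|.\tag{5.3}$$
To see this, fix $\Lambda>1$. On $|\xi|>\Lambda$ the difference of the symbols is $O(\Lambda^{-2}+\varepsilon^2)$. On $|\xi|\le\Lambda$ it tends to zero in $L^3$, and we apply Hölder's inequality with the improved exponents in (4.2). Letting $\delta\to0$ and then $\Lambda\to\infty$ proves (5.3).

**Step 3: the limiting linearization.** On $\mathcal X_0^e\times\mathbb R$ define
$$M(\dot w,\dot\lambda)=\Big(\dot w-2J(Q\dot w)-\tfrac4{15}\dot\lambda\,J\partial_1Q,\ \int\dot w\,\partial_1Q\Big).$$
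The map $\dot w\mapsto J(Q\dot w)$ is bounded from $\mathcal X_0$ to $\mathcal X_1$. It is also compact on $\mathcal X_0$. Indeed, on bounded sets the Fourier transforms of $Q\dot w$ are bounded in $C^1$, and the frequencies $|\xi|>\Lambda$ contribute $O(\Lambda^{-2})$ to the norm. Thus $M$ is Fredholm of index zero.

Suppose $M(\dot w,\dot\lambda)=0$. Since $\dot w$ is bounded, $Q\dot w\in L^2$. Hence $\dot w\in H^2$ and
$$(1-\Delta-2Q)\dot w=\tfrac4{15}\dot\lambda\,\partial_1Q.$$
Pairing with $\partial_1Q$ gives $\dot\lambda=0$. By (1.3) and evenness, $\dot w$ is a multiple of $\partial_1Q$. The second component of $M$ then gives $\dot w=0$. So $M$ is invertible.

The operator $M-I$ maps $\mathcal X_0^e\times\mathbb R$ boundedly into $\mathcal X_1^e\times\mathbb R$. The identity $M^{-1}=I-(M-I)M^{-1}$ therefore shows that $M^{-1}$ is bounded on $\mathcal X_\delta^e\times\mathbb R$, uniformly in $\delta$.

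**Step 4: contraction.** Put $\mathcal F_\varepsilon(w,\lambda)=\big(F_\varepsilon(w,\lambda),\int w\,\partial_1Q\big)$. This map preserves reality and evenness. Since $Q=J(Q^2)$, (5.1) and (5.3) give $\mathcal F_\varepsilon(Q,0)=o(1)$. On the ball of radius $t_0\le1$ about $(Q,0)$, Steps 1 and 2 give
$$\|\mathcal F_\varepsilon'-M\|\le Ct_0+o(1).$$
Fix $t_0$ small. For small $\delta$, the map $I-M^{-1}\mathcal F_\varepsilon$ sends the closed ball into itself and has Lipschitz constant at most $\frac12$. Its fixed point is the required solution, and lies within $O(\|\mathcal F_\varepsilon(Q,0)\|)=o(1)$ of $(Q,0)$.

**Step 5: continuity.** For $\delta>0$ the norms of $\mathcal X_\delta$ are locally uniformly equivalent, and the contraction constant is uniform. So it suffices to show that $F_\varepsilon(w,\lambda)$ is continuous in $\varepsilon$ for fixed $(w,\lambda)$.

Return to the variable $x$, and freeze the value of $\varepsilon$ used in the norms. Then $\varepsilon$ enters only through the factor $\varepsilon^{-2}$, the parameters $c,R$, and $\eta=\varepsilon^2w(\varepsilon\,\cdot)$. Dilations are strongly continuous on $\mathcal X_\delta$, because its exponents are finite. The remainder $r$ is continuous in $(\eta,c,R)$ by Proposition 5. Finally, by (3.9), the quotient $\rho(k;c,R)/\rho_0(k)$ with frozen denominator is continuous in $(c,R)$, uniformly in $k$. These facts give the required continuity. ∎

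By Propositions 5 and 6, we have solitary waves satisfying (1.5) at the Reynolds number $R(\varepsilon)=R_0+\varepsilon\lambda$. It remains to determine this number. In regime (V), we do not yet know that it is positive.

## 6. The Reynolds number

Multiply the Fourier transform of (4.5) by $\varepsilon^{-2}\overline{\hat w}$, integrate in $\xi$, and take real parts.

The term $2\partial_1(\eta^2)$ contributes a multiple of
$$\iint(\xi_1+\xi_1')\,\hat w(\xi)\,\hat w(\xi')\,\hat w(-\xi-\xi')\,d\xi\,d\xi'.$$
This integral converges absolutely because $\langle\xi\rangle\hat w\in L^{3/2}$. It vanishes by symmetry in the three frequencies. The remainder contributes $O(\varepsilon^5)$, since $\omega(\varepsilon\xi)\le\varepsilon|\xi|$ and $|\xi|\hat w\in L^1$. Multiplying by the Plancherel factor $(2\pi)^d$, we obtain
$$I_0+I_1+I_2=O(\varepsilon^5),\tag{6.1}$$
where
$$
\begin{aligned}
I_0&=(2\pi)^d\int\operatorname{Re}\rho_0(\varepsilon\xi)\,|\hat w|^2,\\
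I_1&=(2\pi)^d\int\operatorname{Re}(\rho-\rho_0)(\varepsilon\xi)\,|\hat w|^2,\\
I_2&=(2\pi)^d\operatorname{Re}\int\chi(\varepsilon\xi)\big(G|\xi|^2\hat B_2-R\xi_1^2\hat B_1\big)\overline{\hat w}.
\end{aligned}
$$

Since $\|w-Q\|\to0$, we have $|\xi|^j\hat w\to|\xi|^j\hat Q$ in $L^2$ for $j=1,2$. By (3.9), $|\partial_R\rho(\varepsilon\xi)|\lesssim\varepsilon^2(|\xi|^2+|\xi|^4)$. Thus (3.10), dominated convergence and the radial symmetry of $Q$ give
$$I_1=-(R-R_0)\,\varepsilon^2\Big(\frac8{15d}\|\nabla Q\|_{L^2}^2+o(1)\Big).\tag{6.2}$$

### Proof of Theorem A

In regime (V), both $R$ and $G$ are $O(\varepsilon)$, so $I_2=O(\varepsilon^5)$. In (3.11) the function $b$ is bounded and tends to $\frac13$ at $\kappa=0$. Hence
$$I_0=\frac{\varepsilon^2}3\big(G\|\nabla Q\|_{L^2}^2+\sigma\varepsilon^2\|\Delta Q\|_{L^2}^2\big)+o(\sigma\varepsilon^4).$$
Since $\sigma\ge\sigma_0$, we have $\varepsilon^5=o(\sigma\varepsilon^4)$. So (6.1) and (6.2) give
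$$R(\varepsilon)=dR_c+\frac{5d}8\big(\Gamma_d+o(1)\big)\sigma\varepsilon^2.\tag{6.3}$$

Now let $(R,\theta,\sigma)$ satisfy the hypotheses of the theorem, and define
$$\varepsilon_*^2=\frac{8(R-dR_c)}{5d\,\Gamma_d\,\sigma},\qquad G_0=\frac{4\alpha\Gamma_d}{1-\alpha}.$$
The condition $dR_c\le\alpha R$ implies $G\le\frac14G_0\sigma\varepsilon_*^2$. Thus every $\varepsilon\in[\varepsilon_*/2,2\varepsilon_*]$ belongs to regime (V). On this interval,
$$\delta^2\lesssim\sigma^2\varepsilon_*^2\lesssim R\sigma\le\mu.$$

For small $\mu$, Proposition 6 applies on the whole interval, and (6.3) gives $R(\varepsilon_*/2)<R<R(2\varepsilon_*)$. By continuity, $R(\varepsilon)=R$ for some $\varepsilon$ in the interval. Formula (6.3) then gives $\varepsilon=(1+o(1))\varepsilon_*$ as $R\sigma\to0$. ∎

### Proof of Theorem B

Take $\Sigma_\theta$ from Lemma 2 and work in regime (I). Lemma 2(i) and (3.7) give $|\operatorname{Re}\rho_0(k)|\lesssim\varepsilon^2k^2+k^4$ for all $k$. By dominated convergence,
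$$\varepsilon^{-4}I_0\to-\tfrac56R_c\int Q'^2+\big(\tfrac\sigma3+\gamma\big)\int Q''^2.$$

At $c=2$, the quadratic coefficients of $B_1$ and $B_2$ are $\frac{23}{30}$ and $\frac12$. Since $G=\frac85R_c$ and $R=R_c+O(\varepsilon)$,
$$GB_2-RB_1=\tfrac1{30}R_c\,\varepsilon^4w^2+O(\varepsilon^5)\qquad\text{in }\mathcal X_\delta.$$
Therefore
$$\varepsilon^{-4}I_2\to\tfrac1{30}R_c\int(Q^2)'Q'=\tfrac1{15}R_c\int QQ'^2.$$

Inserting these limits, (6.2) and (1.4) into (6.1), we find
$$\frac8{15}\cdot\frac{R(\varepsilon)-R_c}{\varepsilon^2}\to\frac57\Big(\frac\sigma3+\gamma\Big)-\frac56R_c+\frac2{35}R_c.$$
This is the stated expansion, with $\sigma_\theta=\frac{163}{50}R_c-3\gamma(\theta)$. Continuity of $R(\varepsilon)$ is part of Proposition 6. The last assertion follows from the intermediate value theorem. ∎
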